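# On complete families of irreducible stable curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in positive characteristic the largest dimension of a complete subvariety of the moduli space of irreducible stable $n$-pointed curves of genus $g$ is $g$. If up to $c\le 2g-2+n$ irreducible components are allowed, it is $g-1+c$.

## 1. Results

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $g\ge2$ and $n\ge0$. We write $\overline{\mathcal M}_{g,n}$ for the moduli space of stable $n$-pointed curves of genus $g$ over $k$, and $\mathcal M_{g,n}\subset\mathcal M^{\rm irr}_{g,n}$ for the open subsets of smooth and of irreducible curves. We determine how large a complete subvariety of the latter can be.

**(1.1) Theorem.** *The largest dimension of a complete subvariety of $\mathcal M^{\rm irr}_{g,n}$ is $g$. Every point of $\mathcal M_{g,n}$ lies on a complete subvariety of $\mathcal M^{\rm irr}_{g,n}$ of that dimension.*

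The new part is existence. Diaz [2] bounded the dimension of a complete subvariety of $\mathcal M_g$ by $g-2$, and Looijenga [8] extended this to positive characteristic. Bounds for other open unions of strata follow (Graber–Vakil [4, §5.9]), and the bound $g$ for irreducible curves is among the examples in [9].

For unpointed curves of compact type the bound is $2g-3$. It is attained by the locus of $p$-rank zero (Faber–van der Geer [3]), and for $g\ge3$ it is not attained in characteristic zero (Keel–Sadun [6]). For irreducible curves, the earlier constructions known to me have dimension at most logarithmic in $g$. Choi [1], for instance, obtains complete $d$-dimensional families of smooth curves when $g\ge3\cdot2^{d-1}$ and $p>2$.

Theorem (1.1) is a case of a statement about arbitrary subvarieties. Let $\mathcal M^{[c]}_{g,n}$ be the open set of stable curves with at most $c$ irreducible components. It is $\mathcal M^{\rm irr}_{g,n}$ for $c=1$ and all of $\overline{\mathcal M}_{g,n}$ for $c=2g-2+n$.

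**(1.2) Theorem.** *Let $1\le c\le 2g-2+n$. If $Y$ is a closed subvariety of $\overline{\mathcal M}_{g,n}$, then every point of $Y\cap\mathcal M_{g,n}$ lies on a complete subvariety of $Y\cap\mathcal M^{[c]}_{g,n}$ whose codimension in $Y$ is at most $2g-2+n-c$. The largest dimension of a complete subvariety of $\mathcal M^{[c]}_{g,n}$ is $g-1+c$.*

The proof does not decide whether these bounds are attained in characteristic zero, nor whether Diaz's bound for smooth curves is sharp.

We construct, on a finite cover of $Y$, a family of quadratic differentials with general residues at all nodes of all fibers. The subvariety in (1.1) is a component of the locus where this differential is the square of an abelian differential. On a reducible curve the residue theorem prevents it from being such a square.

The construction rests on Keel's semiampleness theorem [5], which Choi also uses, and on the Cartier operator. The use of that operator to produce sections of Frobenius pull-backs of direct images is familiar from Patakfalvi [10]. The control of the residues comes from (2.6), where we make all logarithmic differentials rational over the base, as one does for Igusa level structures.

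Varieties are irreducible, points are closed, and subvarieties of moduli spaces are taken in the coarse space.

## 2. Proofs

**(2.1)** Fix a closed subvariety $Y\subset\overline{\mathcal M}_{g,n}$ and a point $y\in Y\cap\mathcal M_{g,n}$. The moduli stack has a finite cover by a scheme [7, 16.6]. So there is a family of stable pointed curves
$$(f:C\to S;\ x_1,\dots,x_n)$$
over a normal projective variety $S$ whose classifying map is finite with image $Y$. Choose $o\in S$ over $y$.

By a *finite base change* we mean replacing $S$ by its normalization in a finite, possibly inseparable, extension of $k(S)$, the family by its pull-back, and $o$ by a point above it. This does not change the curves that occur as fibers, and sections already constructed pull back.

Let $Z\subset C$ be the reduced closed subscheme formed by the nodes of the fibers. It is finite over $S$ and misses $C_o$, so it has codimension at least two. The variety $C$ is normal: it satisfies $S_2$ because $f$ is flat with Cohen–Macaulay fibers, and $C-Z$ is smooth over $S$. Put
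$$\omega=\omega_{C/S},\qquad \Sigma=x_1+\dots+x_n,\qquad L=\omega(\Sigma),\qquad E=f_*\omega,\qquad W=f_*(\omega\otimes L).$$
Then $E$ and $W$ are vector bundles of ranks $g$ and $3g-3+n$, and their formation commutes with base change.

Let $e$ be a node of a fiber and $z$ a coordinate on one of its branches. On that branch both $\omega$ and $L$ are generated at $e$ by $dz/z$. The *residue* at $e$ of a section of $\omega\otimes L$ is its value with respect to $(dz/z)^2$. This does not depend on $z$ or on the branch, and it trivializes $\omega\otimes L$ on $Z$. For $s\in S$ we thus have a linear map
$$\rho_s:H^0(S,W)\to k^{Z_s}.$$

Keel's theorem [5, 0.4] says that on the universal curve $\overline{\mathcal M}_{g,n+1}$ the bundle $\omega(\Sigma)$ is semiample in positive characteristic, and that every subvariety on which it is not big lies in the boundary. Since $C$ is finite over $\overline{\mathcal M}_{g,n+1}$, there are a morphism $\varphi:C\to K$ with $\varphi_*\mathcal O_C=\mathcal O_K$ and a very ample bundle $A$ on $K$ such that $\varphi^*A=L^{N_0}$ for some $N_0>0$. No curve contracted by $\varphi$ meets $C_o-\Sigma$.

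**(2.2) Lemma.** *The morphism $\varphi$ is an isomorphism over a neighborhood of $\varphi(C_o-\Sigma)$. The set $\varphi(Z)$ is finite and disjoint from $\varphi(C_o)$.*

*Proof.* The fibers of $\varphi$ are connected, so those which meet $C_o-\Sigma$ are single points. Zariski's main theorem gives the first assertion. As $L^2$ is trivial on $Z$, the set $\varphi(Z)$ is finite.

It remains to show that a fiber of $\varphi$ which meets a section $x_i$ misses $Z$. The bundle $L(-x_i)$ is nef, for it is the pull-back of Keel's bundle for $n-1$ points under the map which forgets $x_i$ and stabilizes. A contracted curve therefore has intersection number $\le0$ with $x_i$. So it lies in $x_i$ or is disjoint from it. By connectedness, a fiber which meets $x_i$ lies in $x_i$, and hence misses $Z$. ∎

**(2.3) Corollary.** *For some $N>0$ there are sections $\tau$ and $\tau_0$ of $L^N$, both without zeros on $Z$, such that $\tau_0$ vanishes on $C_o$ and $\tau$ vanishes identically on no component of a fiber of $f$.*

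*Proof.* Embed $K$ in a projective space by means of $A$, and pull back forms of large degree $l>\dim S$. The existence of $\tau_0$ follows from (2.2).

Since $L$ is ample on the fibers of $f$, the image of a component of a fiber is a curve. Vanishing on this curve imposes at least $l+1$ conditions on forms of degree $l$. So the pairs consisting of a point $s\in S$ and a form which vanishes on a component of $C_s$ make up a constructible set of smaller dimension than the space of forms. A general form therefore serves for $\tau$. ∎

Let $D$ be the divisor of $\tau$. It is finite and flat over $S$, it misses $Z$, and it meets every component of every fiber.

**(2.4)** We recall the Cartier operator $\mathscr C$ on the rational differentials of a smooth curve. If $q=p^a$ and $z$ is a local coordinate, then
$$\mathscr C^a\Big(\sum_i b_iz^i\,\frac{dz}z\Big)=\sum_i b_{qi}^{1/q}z^i\,\frac{dz}z .$$
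So $\mathscr C^a$ preserves regular forms and forms with at most simple poles, and it replaces residues by their $q$th roots. It also satisfies $\mathscr C^a(h^q\beta)=h\,\mathscr C^a(\beta)$.

Hence for a line bundle $M$ on a fiber $C_s$, the rule $\beta\otimes m^q\mapsto\mathscr C^a(\beta)\otimes m$, with $m$ a local generator of $M$, defines a $q^{-1}$-linear map
$$\mathscr C^a:H^0(C_s,\omega\otimes M^q)\to H^0(C_s,\omega\otimes M).$$
In a family this map is defined after an inseparable base change.

**(2.5) Lemma.** *Let $U\subset S$ be open and let $U'$ be its normalization in $k(S)^{1/q}$. Let $M$ be a line bundle on $C_U$ and $\beta$ a section of $\omega\otimes M^q$. Then there is a section of $\omega\otimes M$ on $C_{U'}$ whose restriction to each fiber $C_s$ is $\mathscr C^a(\beta|C_s)$.*

*Proof.* Locally on $C_U-Z$, choose a generator $m$ of $M$ and a function $z$ which defines an étale map to $\mathbb A^1_U$. Then $1,z,\dots,z^{q-1}$ generate the structure sheaf as a module over the subring generated by $\mathcal O_U$ and the $q$th powers.

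Every local function on $U$ is a $q$th power on $U'$. After pulling back we can therefore write
$$\beta=\sum_{i=0}^{q-1}h_i^q\,z^i\,dz\otimes m^q$$
with regular functions $h_i$. The section $h_{q-1}\,dz\otimes m$ has the required restriction to the fibers. As $C_{U'}$ is reduced, these local sections agree on overlaps. The resulting section extends over the nodes, because $C_{U'}$ is normal and the nodes have codimension at least two. ∎

The next lemma supplies the residues.

**(2.6) Lemma.** *After a finite base change the following holds. For every $s\in S$ and every choice of a branch at each node of $C_s$, taking residues along these branches maps $H^0(C,\omega(D))$ onto $k^{Z_s}$.*

*Proof.* We have $H^1(C_s,\omega(D))=H^0(C_s,\mathcal O(-D))^*=0$. So $V=f_*\omega(D)$ is a vector bundle with fibers $V_s=H^0(C_s,\omega(D))$. Since $\omega(D)\subset\omega(pD)$, the Cartier operator acts on each $V_s$. We first arrange that every vector fixed by $\mathscr C$ is the value of a global section of $V$.

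Let $v_1,\dots,v_r$ be a basis of $V$ over an affine open set $U$. By (2.5) we have $\mathscr C(v_j(s))=\sum_i a_{ij}(s)^{1/p}v_i(s)$ with $a_{ij}$ regular on $U$. The vector $\sum_j t_jv_j(s)$ is fixed precisely when
$$t_i^p=\sum_j a_{ij}(s)\,t_j\qquad(i=1,\dots,r).$$
These equations define a scheme which is finite and free over $U$, a basis being given by the monomials with all exponents less than $p$. Thus the fixed vectors form a closed subset $\Lambda$ of the total space of $V$. It is finite over $S$, and each of its irreducible components dominates $S$.

Now pass to a finite normal extension of $k(S)$ which contains the function fields of these components. The equations pull back, so the components of the new $\Lambda$ are again finite and dominant over $S$. They are now also birational to $S$. As $S$ is normal, they are sections of $V$, as desired.

The residue map $V_s\to k^{Z_s}$ is onto. Indeed, prescribe opposite residues on the two branches of each node. On the normalization of each component there is a differential which has these residues, at most simple poles, and at most one further pole, placed at a point of $D$. Together these differentials give an element of $V_s$.

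Like any $p^{-1}$-linear endomorphism over an algebraically closed field, $\mathscr C$ splits $V_s$ into the span of the fixed vectors and a subspace on which it is nilpotent. All residues vanish on the second summand, since $\mathscr C$ takes their $p$th roots. So the span of the fixed vectors maps onto $k^{Z_s}$, and the lemma follows. ∎

We now remove the poles along $D$, at the price of passing to quadratic differentials. The first step of the proof is a pointed form of an argument of Tango [11].

**(2.7) Proposition.** *After a finite base change, evaluation $H^0(S,W)\to W_o$ is onto, and $\rho_s$ maps its kernel onto $k^{Z_s}$ for every $s\in S$.*

*Proof.* Let $M$ be a line bundle of degree at least $2g-2+n$ on the smooth curve $C_o$. We claim that
$$\mathscr C:H^0(C_o,\omega\otimes M^p(-\Sigma))\to H^0(C_o,\omega\otimes M)\tag{$*$}$$
is onto. Its Serre dual is the Frobenius map $H^1(M^{-1})\to H^1(M^{-p}(\Sigma))$. With $F$ the Frobenius of $C_o$, the sequence
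$$0\to M^{-1}\to F_*\big(M^{-p}(\Sigma)\big)\xrightarrow{\ d\ }F_*\big(\omega\otimes M^{-p}(2\Sigma)\big)$$
is exact. The bundle $\omega\otimes M^{-p}(2\Sigma)$ has negative degree, so the image of $d$ has no nonzero sections. Hence the Frobenius map is injective, which proves the claim.

For $0\le r<N_0$ consider the restriction map
$$\varphi_*(\omega\otimes L^r)\to\varphi_*(\omega\otimes L^r|C_o).$$
By (2.2), its cokernel has finite length and is supported on $\varphi(\Sigma\cap C_o)$, and the preimage of that set in $C_o$ is $\Sigma\cap C_o$. So for some $b$ and all these $r$, its image contains $\varphi_*(\omega\otimes L^r(-b\Sigma)|C_o)$. Twisting by powers of $A$ and using Serre vanishing, we find that for all large $q$ every section of $\omega\otimes L^q(-b\Sigma)$ on $C_o$ extends to a section of $\omega\otimes L^q$ on $C$.

Take such a $q=p^a$ with $a\ge1$ and $q\ge pb$, and put $M_1=L^p(-\Sigma)|C_o$. Then $\deg M_1\ge2g-2+n$, and all sections of $\omega\otimes M_1^{q/p}$ extend. Repeated use of $(*)$ shows that $\mathscr C^{a-1}$ maps these sections onto $H^0(C_o,\omega\otimes M_1)$. One more use, with $M=L|C_o$, shows that $\mathscr C$ maps the latter space onto $W_o$. By (2.5), every element of $W_o$ is therefore the value of a global section of $W$ after a finite base change. This remains true after further base changes.

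For the second assertion, take $\tau$ and $\tau_0$ as in (2.3) and make the base change of (2.6). For a sufficiently large power $q=p^a$ we can write
$$q=j-1+N(j+m)\qquad\text{with }1\le j\le N\text{ and }m\ge1 .$$
If $\alpha\in H^0(C,\omega(D))$, then $\alpha\tau$ is a regular section of $\omega\otimes L^N$. Using $\omega\subset L$, we regard
$$\beta_\alpha=(\alpha\tau)^j\,\tau_0^{\,m}$$
as a section of $\omega\otimes L^q$. Apply (2.5) with $M=L$. After one base change, which does not depend on $\alpha$, we obtain sections $\sigma_\alpha$ of $W$. They vanish at $o$, because $\tau_0$ vanishes on $C_o$.

Let $r_e$ be the residue of $\alpha$ along the chosen branch at $e\in Z_s$. The value of $\beta_\alpha$ at $e$ with respect to $(dz/z)^{q+1}$ is $b_er_e^j$, where $b_e\ne0$ depends only on $\tau$, $\tau_0$ and the branch. By (2.4), the residue of $\sigma_\alpha$ at $e$ is $(b_er_e^j)^{1/q}$. The vector $(r_e)$ can be chosen freely by (2.6). Since $k$ is algebraically closed, so can $\rho_s(\sigma_\alpha)$. ∎

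**(2.8)** From now on we assume that (2.7) holds. Put $P=H^0(S,W)$ and let $P_0\subset P$ be the subspace of sections which vanish at $o$.

The square of a section of $\omega$ is a section of $\omega\otimes L$. As the fibers of $f$ are reduced, a nonzero section has nonzero square. Squaring therefore defines a morphism from the bundle of lines in $E$ to the bundle of lines in $W$. So the squares form a closed cone $Q$ in the total space of $W$, and the fibers $Q_s$ have dimension $g$.

Suppose that $C_s$ has $v$ components, and let $\Gamma$ be its dual graph. By the residue theorem, the residues of a section of $\omega$ on $C_s$ lie in $H_1(\Gamma;k)$, a subspace of $k^{Z_s}$ of codimension $v-1$. Let $R_s$ be the image of this subspace under the finite map which squares each coordinate. It is a closed cone of codimension $v-1$ which depends only on $\Gamma$. If we put $B_s=\rho_s^{-1}(R_s)\subset P$, then
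$$\sigma(s)\in Q_s\ \Longrightarrow\ \sigma\in B_s .$$
By (2.7), $B_s$ meets every translate of $P_0$ in codimension $v-1$.

Only finitely many cones $B_s$ occur. For the residue of $\sigma\in P$ is a regular function on the complete reduced scheme $Z$, and so it is constant on each connected component of $Z$. The coordinates of the maps $\rho_s$ thus belong to a finite set of linear forms on $P$, and there are only finitely many dual graphs.

Let $B$ be the union of the $B_s$ for which $C_s$ has more than $c$ components. We conclude that $B$ is a closed cone which meets every translate of $P_0$ in codimension at least $c$.

*Proof of the first assertion of (1.2).* The cone $Q_o$ has codimension $2g-3+n\ge c-1$ in $W_o$. So we can choose independent vectors $w_1,\dots,w_{c-1}\in W_o$ whose span meets $Q_o$ only in $0$. Put $w_0=0$, and let $G$ be the affine space of tuples $(\sigma_0,\dots,\sigma_{c-1})\in P^c$ with $\sigma_i(o)=w_i$. It is nonempty by (2.7).

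For a nonzero $u\in k^c$, the map which sends a tuple to $\sigma_u=\sum u_i\sigma_i$ is an affine surjection from $G$ onto a translate of $P_0$. The condition $\sigma_u\in B$ therefore defines a closed subset of $\mathbb P^{c-1}\times G$ of codimension at least $c$. Such a subset cannot project onto $G$. So we may fix a tuple for which $\sigma_u\notin B$ for all $u\neq0$.

Consider the closed set
$$T=\{(s,[u])\in S\times\mathbb P^{c-1}:\ \sigma_u(s)\in Q_s\}.$$
If $(s,[u])\in T$, then $\sigma_u\in B_s$, and so $C_s$ has at most $c$ components. By the choice of the $w_i$, the fiber of $T$ over $o$ is the single point $t_0=(o,[1:0:\dots:0])$.

We estimate the dimension of $T$ at $t_0$. In the product of the total space of $E$ with $\mathbb A^{c-1}$, consider the locus of triples $(s,\alpha,u)$ with
$$\alpha^2=\sigma_0(s)+u_1\sigma_1(s)+\dots+u_{c-1}\sigma_{c-1}(s).$$
It contains $(o,0,0)$ and is locally given by $3g-3+n$ equations. Each of its components therefore has dimension at least
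$$\dim S+g+(c-1)-(3g-3+n)=\dim Y-(2g-2+n-c).$$
The locus maps to $T$ with finite fibers, since $\alpha^2$ determines $\alpha$ up to sign. So $t_0$ lies on a component $T_0$ of $T$ of at least this dimension.

The map $T_0\to S$ has a nonempty finite fiber over $o$, and $S\to Y$ is finite. Hence the image of $T_0$ in $Y$ has the same dimension as $T_0$. This image is complete, contains $y$, and lies in $\mathcal M^{[c]}_{g,n}$. ∎

For completeness we derive the known upper bound. It uses Diaz's theorem in characteristic $p$ [8, p. 412]: for $h\ge2$, a complete subvariety of $\mathcal M_h$ has dimension at most $h-2$.

**(2.9) Lemma.** *A complete subvariety $X$ of $\mathcal M^{[c]}_{g,n}$ has dimension at most $g-1+c$.*

*Proof.* A complete subvariety of $\mathcal M_{h,m}$ has dimension at most $\max(h-1,0)$. For $h\le1$ this holds because the space is affine. For $h\ge2$ it follows from Diaz's theorem, because $\mathcal M_{h,1}\to\mathcal M_h$ has one-dimensional fibers and $\mathcal M_{h,m}\to\mathcal M_{h,1}$ is affine for $m\ge1$.

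Let $\delta$ be the largest number of nodes of a curve in $X$. In the deformation space of such a curve, the locus where all its nodes persist is given by $\delta$ equations. So $X$ has a closed subvariety of codimension at most $\delta$ which lies in a single stratum of $\delta$-nodal curves. This stratum is a finite quotient of a product $\prod_{i=1}^v\mathcal M_{g_i,n_i}$ with $v\le c$ and $\delta+\sum(g_i-1)=g-1$. Therefore
$$\dim X\le\delta+\sum_i\max(g_i-1,0)\le g-1+c.\qquad∎$$

*Proof of the second assertion of (1.2) and of (1.1).* Apply the first assertion of (1.2) to $Y=\overline{\mathcal M}_{g,n}$. Through any point of $\mathcal M_{g,n}$ we obtain a complete subvariety of $\mathcal M^{[c]}_{g,n}$ of dimension at least
$$(3g-3+n)-(2g-2+n-c)=g-1+c.$$
By (2.9) this is its exact dimension, and no larger dimension occurs. The case $c=1$ is (1.1). ∎
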